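# The denaturation transition with relevant disorder is of infinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the disordered Poland–Scheraga (pinning) model and its generalization with asymmetric loops. We prove that whenever the quenched and annealed critical points differ, the free energy vanishes faster than every power at the critical point. For the pinning model with a power-law loop distribution we prove stretched-exponential upper and lower bounds. We also show that the critical polymer is delocalized, with contacts only near its two ends. The proofs do not require knowing the critical point.

## 1. Introduction

### 1.1 The model

Let $\mathbb N=\{1,2,\dots\}$, $d\ge1$ and $\alpha>0$. For $x\in\mathbb N^d$ put $|x|=x_1+\dots+x_d$ and
$$K(x)=L(|x|)\,|x|^{-d-\alpha},\qquad \sum_{x\in\mathbb N^d}K(x)=1,$$
where $L>0$ is slowly varying. Set $K=0$ outside $\mathbb N^d$.

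Let $(\omega_x)$ be i.i.d., centered, of unit variance, with all exponential moments finite. Fix $\beta>0$. For $h\in\mathbb R$ write $\xi_x=e^{\beta\omega_x+h}$, and let $\xi$ be a generic copy of $\xi_x$. The partition functions are
$$Z_{x,y}=\sum_{k\ge0}\ \sum_{x=x_0,x_1,\dots,x_k=y}\ \prod_{j=1}^kK(x_j-x_{j-1})\,\xi_{x_j},\qquad Z_y=Z_{0,y},$$
so that $Z_{x,x}=1$. The points $x_j$ are the *contacts* of the path.

For $d=1$ this is the disordered pinning, or Poland–Scheraga, model. For $d=2$ it is the generalized Poland–Scheraga (gPS) model of Berger, Giacomin and Khatib [BGK].

With $\mathbf 1=(1,\dots,1)$, the free energy
$$F(h)=\lim_{n\to\infty} n^{-1}\log Z_{n\mathbf 1}$$
exists almost surely and in $L^1$ by superadditivity. It is nonnegative, nondecreasing and convex [G, BGK]. The quenched critical point is $h_c=\max\{h:F(h)=0\}$. The annealed one is $h_a=-\log\mathbb E e^{\beta\omega}\le h_c$. Our standing hypothesis is
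$$h_c>h_a,\qquad\text{that is,}\qquad \mathbb E\xi>1\ \text{ at } h=h_c. \tag{R}$$

Hypothesis (R) is known to hold in the following cases:

- $d=1$ and every $\beta>0$, if $\alpha>1/2$ [DGLT, AZ1, BL], or if $\alpha=1/2$ and $L$ is bounded [GLT, BL];
- $d=1$ and every $\alpha>0$, if $\omega$ is unbounded above and $\beta$ is large [T2];
- $d=2$, $\alpha>1$ and every $\beta>0$ [BGK, Theorem 1.4].

### 1.2 What was known

For $d=1$, the best upper bound under (R) has been the smoothing inequality
$$F(h_c+\delta)\le C\delta^2$$
of Giacomin and Toninelli [GT], extended in [CdH]. I know of no quantitative lower bound near $h_c$ under (R). For $\alpha=1/2$ the pure exponent is already $2$, and it was open whether disorder changes it [BGK, §1].

For $d=2$ no smoothing was known in this model. Conjecture 1.5 of [BGK] proposes that the critical exponent is at least $\min\{2\alpha/(\alpha+1),4/3\}$ when $\alpha>1$.

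For $d=1$, physicists predict an essential singularity. Tang and Chaté [TC] and Derrida and Retaux [DR] predict $\exp(-c/\sqrt\delta)$, while Monthus [M] predicts $\exp(-c/\delta)$.

Infinite order has been proved for related models whose critical point is explicit: the Derrida–Retaux toy recursion [CDDHLS], the $\alpha=0$ copolymer [BGL], and pinning of the two-dimensional free field [L3]. The extension to an implicit critical point is singled out in [BGL] as a major problem. Lacoin [L2] has since achieved this for a different model, the directed polymer in transverse dimension at least $3$.

Concerning paths in $d=1$, Mourrat [Mo] and Alexander and Zygouras [AZ2] treat $h<h_c$. At $h_c$, the known bound on the number of contacts is $n^{1/2+\varepsilon}$ [L1].

### 1.3 Results

Throughout, $\theta_c=d/(d+\alpha)$.

**Theorem 1 (infinite order).** *Let $d\ge1$ and assume (R). Then*
$$\lim_{\delta\downarrow0}\frac{\log F(h_c+\delta)}{\log\delta}=+\infty .$$

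This proves the infinite-order prediction for the pinning model, including the marginal case $\alpha=1/2$ with bounded $L$. It also proves Conjecture 1.5 of [BGK], with exponent $+\infty$. The gPS free energies for other ratios of strand lengths are comparable to $F$ [BGK, Proposition 2.1], so they are covered too.

Hypothesis (R) cannot be dropped. The exponent is $1/\alpha$ for small $\beta$ when $d=1$, $\alpha<1/2$ [A, T1, L1], and when $d=2$, $\alpha<1$ [BGK].

For the quantitative results we assume
$$d=1,\qquad c\,n^{-s}\le K(n)\le C\,n^{-s}\quad\text{with } s=1+\alpha. \tag{P}$$

**Theorem 2 (essential singularity).** *Assume (R) and (P). Let $\kappa=1/3$ if $\alpha<1$, let $\kappa=1/(2+\alpha)$ if $\alpha>1$, and let $\kappa\in(0,1/3)$ be arbitrary if $\alpha=1$. There are $c,C>0$ such that, for all small $\delta>0$,*
$$\exp\big(-C\delta^{-1}\log(1/\delta)\big)\ \le\ F(h_c+\delta)\ \le\ \exp\big(-c\,\delta^{-\kappa}\big).$$

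For $d=1$, let $\mathbf P_n$ be the probability measure on paths from $0$ to $n$ given by their weights in $Z_n$.

**Theorem 3 (the critical polymer).** *Assume (R), let $h=h_c$, and let $S=\sum_xZ_x$.*

1. *For every $d$, $\ \mathbb P(S>t)\le Ct^{-\theta_c}$ for all $t\ge1$. In particular $S<\infty$ almost surely.*
2. *Under (P), also $\mathbb P(S>t)\ge ct^{-\theta_c}$ for all $t\ge1$.*
3. *Under (P), $\ \lim_{m\to\infty}\sup_n\mathbb E\,\mathbf P_n\big(\text{there is a contact in }(m,n-m)\big)=0$.*

I do not determine the exact power of $\delta$ in Theorem 2; both physical predictions lie within the bounds. Here "infinite order" means vanishing faster than every power. I make no claim about the higher derivatives of $F$ at $h_c$.

### 1.4 Method

The main step is Proposition 3.2. At $h_c$, the absence of very attractive rare regions gives a power-law tail bound on the supremum of the free partition function. Under (R) that process is a submartingale whose compensator is essentially $S$, so $S$ obeys the same bound. Inserting a rare block after each site turns this into a bound on $\sum_x\mathbb E Z_x^\theta$, and that sum controls the response to a change in $h$.

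Several ingredients come from earlier work:

- Lemma 2.1 is a form of the rare-stretch strategy [BG, GT].
- Lemma 2.2 is a mean-field differential inequality as in [AN].
- Criterion (6.1) is that of [DGLT].
- The plan of perturbing fractional moments from an implicit critical point parallels [L2], and the use of stopping times for tail bounds is in the spirit of [JL].

## 2. Fractional moments

Sums over $x$ run over $\{0\}\cup\mathbb N^d$. For $0<\theta\le1$ we use $(\sum a_i)^\theta\le\sum a_i^\theta$ without comment. For such $\theta$ and $\lambda\ge0$, define
$$A_\theta(x)=\mathbb E Z_x^\theta,\qquad S(\lambda)=\sum_xe^{-\lambda|x|}Z_x,\qquad \chi(\theta,\lambda)=\sum_xe^{-\theta\lambda|x|}A_\theta(x),$$
$$f(\theta,h)=\min\{\lambda\ge0:\ A_\theta(x)\le e^{\theta\lambda|x|}\text{ for all }x\}.$$
The function $f$ is finite and nondecreasing in both variables. Jensen's inequality gives $F(h)\le d\,f(\theta,h)$.

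We have $Z_{x+y}\ge Z_xZ_{x,x+y}$, with independent factors. Hence $A_\theta(kx)\ge A_\theta(x)^k$, and so
$$A_\theta(x)\le C(1+|x|)^Ce^{\theta\lambda|x|}\ \text{ for all }x\quad\Longrightarrow\quad f(\theta,h)\le\lambda. \tag{2.1}$$

**Lemma 2.1.** $f(\theta_c,h_c)=0$.

*Proof.* Let $h=h_c$. Fix $x\in\mathbb N^d$ and $t\ge e$ such that $p=\mathbb P(Z_x\ge t)>0$. Put
$$\ell=|x|+1,\qquad m=\lceil(p^{-1}\log t)^{1/d}\rceil,\qquad n=(m+1)\ell .$$
For $j\ge0$ consider the grid $jn\mathbf 1+\ell\{1,\dots,m\}^d$. Call a grid point $y$ *good* if $Z_{y,y+x}\ge t$. These events are independent of each other and of $(\xi_z)_{z\in\ell\mathbb N^d}$. Each grid contains a good point with probability at least $1-1/t$.

Let $y_j$ be the first good point of grid $j$ in a fixed order, or its first point if none is good. Restrict $Z_{kn\mathbf 1}$ to the following paths. For each $j<k$ the path jumps to $y_j$, and if $y_j$ is good it continues in any way to $y_j+x$. At the end it jumps to $kn\mathbf 1$.

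Each of the $k+1$ connecting jumps has weight at least $K_*=\min\{K(z):z\in\mathbb N^d,\ |z|\le2dn\}$. Therefore
$$\mathbb E\log Z_{kn\mathbf 1}\ge k(1-1/t)\log t+(k+1)(\log K_*+h).$$
Divide by $k$ and let $k\to\infty$. Since $F(h_c)=0$, we get $tK_*\le e^{1-h}$.

Fix $\theta<\theta'<\theta_c$. Slow variation gives $K_*\ge cn^{-d/\theta'}$, so
$$c\,t^{\theta'}\le n^d\le(3\ell)^dp^{-1}\log t.$$
Thus $\mathbb P(Z_x\ge t)\le C|x|^dt^{-\theta'}\log t$, which gives $A_\theta(x)\le C|x|^d$. By (2.1), $A_\theta\le1$. Now let $\theta\uparrow\theta_c$. ∎

**Lemma 2.2.** *There is $N_0$ with the following property. Let $N\ge N_0$ and $\theta\in[\theta_c/2,1]$, with $f(\theta,h_c)=0$. If $\delta>0$ satisfies*
$$\delta\Big(1+\sum_{|x|\le N}A_\theta(x)\Big)<1,$$
*with $A_\theta$ evaluated at $h_c$, then $F(h_c+\delta)\le dN^{-1/2}$.*

*Proof.* Put $\lambda=N^{-1/2}$. At $h_c$ we have $A_\theta\le1$. So for $N\ge N_0$ the terms $|x|>N$ contribute at most $1$ to $\chi(\theta,\lambda)$, and $\chi(\theta,\lambda)<1/\delta$ at $h_c$.

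For every $h$ and $x\in\mathbb N^d$, we have $\partial_hZ_x=\sum_{y\in\mathbb N^d}Z_yZ_{y,x}$. Each term is at most $Z_x$, so
$$\partial_hZ_x^\theta\le\sum_y(Z_yZ_{y,x})^\theta.$$
Let $\chi_R(h)$ be the sum $\chi(\theta,\lambda)$ restricted to $|x|\le R$. By independence $\chi_R'\le\chi_R^2$, that is, $(1/\chi_R)'\ge-1$. Hence $\chi_R(h_c+\delta)$ is bounded in $R$. By (2.1), $f(\theta,h_c+\delta)\le\lambda$. ∎

## 3. The total weight of all paths

Let $\mathcal F_n=\sigma(\xi_y:|y|\le n)$. We first control the overshoot of a stopped process.

**Lemma 3.1.** *Let $\sigma\in\{0,1\}$ and suppose $a=\mathbb E\xi-\sigma>0$. Let $X_n\ge0$ satisfy $X_0=1$ and*
$$X_n-X_{n-1}=\sum_{|y|=n}u_y(\xi_y-\sigma),$$
*where the $u_y\ge0$ are $\mathcal F_{n-1}$-measurable and $\sum_{|y|=n}u_y\le X_{n-1}$. For $t\ge1$ let $T=\inf\{n:X_n>t\}$, and let $X^*=\sup_nX_n$. Choose $b>0$ with $\mathbb E[\xi;\xi>b]\le a/2$. Then*
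$$\mathbb E\sum_{0<|y|\le T}u_y\xi_y\le\frac{2(1+b)\,\mathbb E\xi}{a}\ \mathbb E[X^*\wedge t].$$

*Proof.* For $k\ge1$ let $T_k=T\wedge k$ and $v=\mathbb E\sum_{0<|y|\le T_k}u_y\le kt$. Since $\{T\ge n\}\in\mathcal F_{n-1}$, we have $\mathbb EX_{T_k}=1+av$. On the other hand $X_{T_k-1}\le X^*\wedge t$, so
$$X_{T_k}\le(1+b)(X^*\wedge t)+\sum_{0<|y|\le T_k}u_y\xi_y1_{\{\xi_y>b\}}.$$
Taking expectations gives $av\le(1+b)\mathbb E[X^*\wedge t]+av/2$. Finally $\mathbb E\sum_{0<|y|\le T_k}u_y\xi_y=v\,\mathbb E\xi$. Let $k\to\infty$. ∎

Put $z_\lambda=\sum_xK(x)e^{-\lambda|x|}$. By (R) we can fix $\lambda_0\in(0,1/2]$ with $z_{\lambda_0}e^{h_c-h_a}>1$.

**Proposition 3.2.** *Let $h\in[h_c,h_c+1]$, $\lambda\in[0,\lambda_0]$ and $\theta\in(0,1)$. If $f(\theta,h)\le\lambda$, then*
$$\mathbb P(S(\lambda)>t)\le Ct^{-\theta}\quad(t\ge1),\qquad \mathbb E S(\lambda)^{\theta'}\le\frac C{\theta-\theta'}\quad(0<\theta'<\theta).$$
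*The constant is uniform in $h$, in $\lambda$, and in $\theta$ in compact subsets of $(0,1)$.*

*Proof.* Replace $K(x)$ by $K(x)e^{-\lambda|x|}/z_\lambda$ and $\xi$ by $z_\lambda\xi$. This multiplies $Z_x$ by $e^{-\lambda|x|}$. So we may assume $\lambda=0$, provided we use only that $K$ is a probability on $\mathbb N^d$, that $A_\theta\le1$, and that $\mathbb E\xi>1$. After the replacement, $\mathbb E\xi^\theta$ is bounded below, and the constant of Lemma 3.1 is bounded above, uniformly in the parameters.

For $|y|>n$ define
$$\mu_n(y)=\sum_{|x|\le n}Z_xK(y-x),\qquad\text{and set}\qquad W_n=\sum_{|y|>n}\mu_n(y).$$
This is the free partition function. We have $W_0=1$, and $Z_y=\mu_{n-1}(y)\xi_y$ for $|y|=n$. Consequently
$$W_n-W_{n-1}=\sum_{|y|=n}\mu_{n-1}(y)(\xi_y-1). \tag{3.1}$$

*Step 1: $\mathbb EW_T^\theta\le1/\mathbb E\xi^\theta$ for every bounded stopping time $T$.*

For $\varepsilon>0$ let $S_y^\varepsilon=\sum_xe^{-\varepsilon|x|}Z_{y,y+x}$. Its moment $g=\mathbb E(S^\varepsilon_y)^\theta$ does not depend on $y$, and $1\le g<\infty$ because $A_\theta\le1$. Decomposing paths at their first contact beyond level $n$ gives
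$$S_0^\varepsilon\ge\sum_{|y|>n}e^{-\varepsilon|y|}\mu_n(y)\,\xi_yS_y^\varepsilon .$$
Each $\xi_yS_y^\varepsilon$ in this sum is independent of $\mathcal F_n$ and has $\theta$-moment $g\,\mathbb E\xi^\theta$.

By concavity, $(\sum w_yV_y)^\theta\ge(\sum w_y)^{\theta-1}\sum w_yV_y^\theta$ for nonnegative $V_y$ and weights $w_y\ge0$ of finite positive sum. Therefore
$$\mathbb E\big[(S_0^\varepsilon)^\theta\mid\mathcal F_n\big]\ge\Big(\sum_{|y|>n}e^{-\varepsilon|y|}\mu_n(y)\Big)^\theta g\,\mathbb E\xi^\theta.$$
Multiply by $1_{\{T=n\}}$, take expectations and sum over $n$. The left side becomes $g$. Cancelling $g$ and letting $\varepsilon\downarrow0$ proves the claim.

*Step 2.* Let $T=\inf\{n:W_n>t\}$ and $W^*=\sup_nW_n$. Step 1, applied to $T\wedge k$, gives
$$\mathbb P(W^*>t)=\mathbb P(T<\infty)\le Ct^{-\theta}.$$
Hence $\mathbb E[W^*\wedge t]\le Ct^{1-\theta}$. By (3.1), Lemma 3.1 applies with $\sigma=1$ and yields
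$$\mathbb E\sum_{|y|\le T}Z_y\le Ct^{1-\theta}.$$
On $\{T=\infty\}$ this sum equals $S$. Markov's inequality gives $\mathbb P(S>t)\le\mathbb P(T<\infty)+Ct^{-\theta}\le Ct^{-\theta}$. The moment bound follows by integration. ∎

Lemma 2.1 and Proposition 3.2 prove **Theorem 3(1)**.

## 4. Proof of Theorem 1

We work at $h=h_c$. Let
$$\theta_*=\sup\{\theta\le1:\ f(\theta,h_c)=0\}.$$
By continuity of moments, $f(\theta_*,h_c)=0$. By Lemma 2.1, $\theta_*\ge\theta_c$.

Moreover $\theta_*<1$. Indeed $\chi(1,\lambda_0)=\sum_k(z_{\lambda_0}\mathbb E\xi)^k=\infty$, which rules out $A_1\le1$. Proposition 3.2 therefore gives
$$\mathbb ES^\theta<\infty\qquad\text{for all }0<\theta<\theta_*. \tag{4.1}$$

Fix $\varepsilon>0$. Choose $\theta_c/2\le\theta<\theta_*<\theta'<1$ with $d(1-\theta/\theta')<\varepsilon$. We show that
$$\sum_{|x|\le N}A_\theta(x)\le N^\varepsilon\qquad\text{for all large }N. \tag{4.2}$$

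*A rare block.* There are $w\in\mathbb N^d$ and $t>1$ such that
$$p:=\mathbb P(Z_w\ge t)>t^{-\theta'}.$$
Otherwise $A_{\theta''}$ would be bounded for $\theta_*<\theta''<\theta'$, and (2.1) would contradict the definition of $\theta_*$. Markov's inequality gives $p\le t^{-\theta_*}<1$. We fix $w$, $t$ and $p$.

Given $N\ge2$, let $k$ be the least integer with $p^k\le N^{-d}$. Then $k\le C\log N$ and $p^k\ge pN^{-d}$. Define
$$E_x=\{Z_{x+jw,\,x+(j+1)w}\ge t\ \text{ for }0\le j<k\},\qquad H=\sum_{|x|\le N}1_{E_x}.$$
The event $E_x$ has probability $p^k$ and is independent of $Z_x$.

*There are few such blocks.* Split the points $x$ into their $(k|w|)^d$ residue classes modulo $k|w|$ in each coordinate. Within one class the events $E_x$ are independent, and their probabilities add up to at most $2$. So the number of them that occur has an exponential moment bounded by an absolute constant. By Minkowski's inequality,
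$$\|H\|_q\le C_q(\log N)^d\qquad\text{for every }1\le q<\infty.$$

*Inserting the block.* On $E_x$ we have $t^kZ_x\le Z_{x+kw}\le S$. Hence
$$t^{k\theta}\sum_{|x|\le N}Z_x^\theta1_{E_x}\le H\,S^\theta.$$
Take expectations. Hölder's inequality and (4.1) give
$$(t^\theta p)^k\sum_{|x|\le N}A_\theta(x)\le C(\log N)^d .$$
Since $t>p^{-1/\theta'}$, we have $(t^\theta p)^{-k}\le(N^d/p)^{1-\theta/\theta'}$. This proves (4.2).

Finally apply Lemma 2.2 with $N=\lfloor(3\delta)^{-1/\varepsilon}\rfloor$. It gives $F(h_c+\delta)\le C\delta^{1/(2\varepsilon)}$ for small $\delta$. As $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

## 5. One dimension: upper bounds

From now on we assume (P), so $\theta_c=1/s$. Constants are uniform over
$$h\in[h_c,h_c+1],\qquad\lambda\in[0,\lambda_0],\qquad\theta\in\Theta=[\theta_c/2,(1+\theta_c)/2].$$
Put $\gamma=1/\kappa-1$. Thus $\gamma=\max\{2,s\}$ if $s\ne2$, and $\gamma>2$ if $s=2$. Write
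$$B(n)=e^{-\theta\lambda n}A_\theta(n).$$

Decomposing according to the jump that crosses a point $k$, with $0\le k<n$, gives
$$Z_n=\sum_{0\le i\le k<j\le n}Z_i\,K(j-i)\,\xi_jZ_{j,n}. \tag{5.1}$$
In this sum $K(j-i)\le CK(j-k)$. It follows that
$$Z_n\le C\Big(\sum_{i\le k}Z_i\Big)Z_{k,n}\qquad(0\le k\le n). \tag{5.2}$$

**Lemma 5.1.** *If $G=\mathbb ES(\lambda)^\theta<\infty$, then $B(n)\le CG^\gamma(n+1)^{-s\theta}$ for all $n\ge0$.*

*Proof.* Note that $G\ge1$. Fix $N$ and let $M=\max_{1\le n\le N}n^{s\theta}B(n)$. Fix $1\le n\le N$ and put $\widetilde Z_j=\xi_jZ_{j,n}/\xi_n$. By reflection, $(\widetilde Z_{n-i})_{0\le i<n}$ has the law of $(Z_i)_{0\le i<n}$.

For $0\le k<n/2$ and dyadic $r\in\{1,2,4,\dots\}$ with $r\le n$, set
$$Y_{k,r}=e^{-\lambda k}\sum_{k-2r<i\le k}Z_i,\qquad \widetilde Y_{k,r}=e^{-\lambda(n-k)}\sum_{k<j\le k+2r}\widetilde Z_j,$$
with indices restricted to $[0,n]$. These two variables are independent.

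Consider the terms of (5.1) with $r\le j-i<2r$. Let $D_{k,r}$ be the $\theta$-moment of their contribution to $e^{-\lambda n}Z_n/\xi_n$. For every $k$,
$$B(n)\le C\sum_rD_{k,r},\qquad D_{k,r}\le Cr^{-s\theta}\,\mathbb EY_{k,r}^\theta\ \mathbb E\widetilde Y_{k,r}^\theta .$$

Let $\langle\cdot\rangle$ denote the average over $0\le k<n/2$, and put $u=(r/n)^\theta$. We have $\sum_kY_{k,r}\le2rS(\lambda)$, and the reflected bound holds for $\widetilde Y$. By concavity,
$$\langle\mathbb EY_{k,r}^\theta\rangle\le CuG,\qquad\langle\mathbb E\widetilde Y_{k,r}^\theta\rangle\le CuG. \tag{5.3}$$
The Cauchy–Schwarz inequality then gives
$$\big\langle(n^{s\theta}D_{k,r})^{1/2}\big\rangle\le Cu^{1-s/2}G. \tag{5.4}$$

For small $r$ we use a different bound. Since $Z_{k,n}/\xi_n=\sum_{j>k}K(j-k)\widetilde Z_j$, we have
$$r^{-s}\widetilde Y_{k,r}\le Ce^{-\lambda(n-k)}Z_{k,n}/\xi_n.$$
Hence $r^{-s\theta}\mathbb E\widetilde Y^\theta_{k,r}\le CB(n-k)\le CMn^{-s\theta}$. Together with (5.3), this gives
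$$\langle n^{s\theta}D_{k,r}\rangle\le CuGM. \tag{5.5}$$

Now use (5.5) for $u\le\varepsilon/G$ and (5.4) for $u>\varepsilon/G$. The values of $u$ form a geometric progression in $(0,1]$, so
$$(n^{s\theta}B(n))^{1/2}\le C(\varepsilon M)^{1/2}+CG\sum_{r:\,u>\varepsilon/G}u^{1-s/2}\le C(\varepsilon M)^{1/2}+C_\varepsilon G^{\gamma/2}.$$
Choose $\varepsilon$ with $C\varepsilon^{1/2}\le1/2$ and maximize over $n\le N$. We obtain $M\le CG^\gamma$, uniformly in $N$. ∎

**Proof of the upper bound in Theorem 2.** Take $h=h_c$, $\lambda=0$ and $\theta=\theta_c-1/\log N$, with $N$ large. Lemma 2.1 and Proposition 3.2 give $G\le C\log N$. By Lemma 5.1,
$$\sum_{n\le N}A_\theta(n)\le C(\log N)^\gamma\sum_{n\le N}(n+1)^{-1+s/\log N}\le C(\log N)^{1/\kappa}.$$
Apply Lemma 2.2 with $N=\lfloor\exp(c\delta^{-\kappa})\rfloor$ and $c$ small. ∎

**Proof of Theorem 3(3).** Take $h=h_c$, $\lambda=0$ and $\theta=\theta_c/2$. Then $G$ and $M$ are bounded by constants. Given $n$ and $\varepsilon>0$, (5.5) provides a deterministic $k$ with
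$$\sum_{r\le\varepsilon n}D_{k,r}\le C\varepsilon^\theta n^{-s\theta}.$$
The remaining terms of (5.1) have $K(j-i)\le C(\varepsilon n)^{-s}$.

A path with a contact in $(m,n-m)$ has $i>m$ or $j<n-m$. The remaining terms of this kind contribute to $Z_n/\xi_n$ a quantity whose $\theta$-moment is at most $C(\varepsilon n)^{-s\theta}G\,\mathbb E(\sum_{i>m}Z_i)^\theta$.

We have $Z_n/\xi_n\ge K(n)$, and a probability is at most its own $\theta$-th power. Therefore
$$\mathbb E\,\mathbf P_n\big(\text{contact in }(m,n-m)\big)\le C\varepsilon^\theta+C\varepsilon^{-s\theta}\,\mathbb E\Big(\sum_{i>m}Z_i\Big)^\theta .$$
Let $m\to\infty$, using dominated convergence, and then let $\varepsilon\to0$. ∎

## 6. One dimension: lower bounds

Define
$$\varrho_k(\theta,\lambda,h)=\mathbb E\xi^\theta\sum_{0\le i\le k<j}B(i)\,K(j-i)^\theta e^{-\theta\lambda(j-i)}.$$
Take $\theta$-moments in (5.1), multiply by $e^{-\theta\lambda n}$, and sum over $k<n\le R$. This gives $\sum_{k<n\le R}B(n)\le\varrho_k\sum_{n\le R}B(n)$. With (2.1) we obtain
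$$\varrho_k<1\quad\Longrightarrow\quad\chi(\theta,\lambda)\le\frac1{1-\varrho_k}\sum_{n\le k}B(n)\quad\text{and}\quad f(\theta,h)\le\lambda. \tag{6.1}$$

**Lemma 6.1.** *For all small $\eta>0$, $\ f(\theta_c+\eta,h_c)\ge\exp(-C\eta^{-1}\log(1/\eta))$.*

*Proof.* It suffices to prove this lower bound for every $\lambda\in(0,\lambda_0]$ with $\lambda\ge f(\theta_c+\eta,h_c)$. Put $\theta=\theta_c+\eta/2$, $\zeta=s\eta/2$ and $k=\lfloor1/\lambda\rfloor$. Proposition 3.2 and Lemma 5.1 give
$$A_\theta(i)\le C\eta^{-\gamma}(i+1)^{-1-\zeta}\qquad(i\le k).$$
Consequently
$$\varrho_k(\theta,0,h_c)\le C\eta^{-\gamma-1}\sum_{i\le k}(i+1)^{-1-\zeta}(k+1-i)^{-\zeta}\le C\eta^{-\gamma-2}k^{-\zeta},$$
where the last step splits the sum at $k/2$.

If the left side were less than $1$, by continuity it would remain so at some $h>h_c$. Then (6.1) would give $F(h)=0$, which is false. Hence $k^\zeta\le C\eta^{-\gamma-2}$, which is the required bound. ∎

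**Lemma 6.2.** *Suppose $f(\theta,h)\le\lambda$, and $\mathbb ES(\lambda)^{\theta'}=\infty$ for all $\theta'>\theta$. Then $\mathbb P(S(\lambda)>t)\ge ct^{-\theta}$ for all $t\ge1$.*

*Proof.* Let $S_n=\sum_{i\le n}e^{-\lambda i}Z_i$ and $T=\inf\{n:S_n>t\}$. By (5.2), for every $R$,
$$S_R\le t+C\,1_{\{T<\infty\}}S_T\,S_R',$$
where $S'_R$ is computed in the environment shifted by $T$. On $\{T<\infty\}$ it is independent of $\mathcal F_T$ and has the law of $S_R$.

Let $\theta<\theta'<1$. Then
$$\mathbb ES_R^{\theta'}\le t^{\theta'}+C\,\mathbb E[S_T^{\theta'};T<\infty]\ \mathbb ES_R^{\theta'}.$$
Since $\mathbb ES_R^{\theta'}$ is finite and tends to infinity with $R$, this forces $\mathbb E[S_T^{\theta'};T<\infty]\ge c$.

Lemma 3.1 applies to $(S_n)$ with $\sigma=0$. Together with Proposition 3.2, it gives
$$\mathbb E[S_T;T<\infty]\le C\,\mathbb E[S(\lambda)\wedge t]\le Ct^{1-\theta}.$$
By Hölder's inequality, $c\le(Ct^{1-\theta})^{\theta'}\,\mathbb P(T<\infty)^{1-\theta'}$. Let $\theta'\downarrow\theta$. ∎

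**Proof of Theorem 3(2).** By Lemma 6.1 and (2.1), $A_{\theta'}$ is unbounded at $h_c$ for every $\theta'\in(\theta_c,1]$. So $\mathbb ES^{\theta'}=\infty$ for all $\theta'>\theta_c$. Apply Lemma 6.2 with $\theta=\theta_c$ and $\lambda=0$. ∎

The next lemma is a quantitative rare-stretch bound. Its blocks are defined by stopping times, which avoids the factor $|x|^d$ lost in Lemma 2.1.

**Lemma 6.3.** *For $\theta\in\Theta$ and $t\ge1$,*
$$\mathbb P(S(\lambda)>t)\le C\chi(\theta,\lambda)\big(t^{-\theta_c}+F(h)\big).$$

*Proof.* Let $t\ge2$. Write
$$Z[a,b]=\xi_aZ_{a,b},\qquad V(i,n)=\sum_{i<a\le b\le n}Z[a,b].$$
Define $T_0=0$ and, for $k\ge1$,
$$T_k=\min\{n>T_{k-1}:1+V(T_{k-1},n)>t\},\qquad \ell_k=T_k-T_{k-1},\qquad V_k=V(T_{k-1},T_k).$$
The pairs $(\ell_k,V_k)$ are i.i.d., and $V_k\ge t/2$. The mean $m=\mathbb E\ell_1$ is finite because $V(0,n)\ge\xi_1+\dots+\xi_n$. Lemma 3.1 applies to $X_n=1+V(0,n)$ with $\sigma=0$, and gives $\mathbb EV_1\le Ct$.

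*Step 1: a lower bound on $m$.* Restrict to paths that visit each of the first $k$ blocks $(T_{j-1},T_j]$, and sum over their first and last contacts in each block. With $\ell_0=0$,
$$Z_{T_k+1}\ge\xi_{T_k+1}\,(t/2)^k\prod_{j=0}^kc\,(\ell_j+\ell_{j+1})^{-s}.$$
The law of large numbers and Jensen's inequality give $mF(h)\ge\log t-s\log m-C$. So either $mF(h)\ge1$ or $m\ge ct^{\theta_c}$. In both cases
$$1/m\le Ct^{-\theta_c}+F(h). \tag{6.2}$$

*Step 2: comparison with $S(\lambda)$.* Let $Q_n=\sum_{a=1}^ne^{-\lambda(n-a)}Z[a,n]$. By reflection, $Q_n$ has the law of $\xi\sum_{i<n}e^{-\lambda i}Z_i$, with $\xi$ independent of the sum.

Group the terms of $Q_n$ by the block containing $a$. A block not yet completed at time $n$ contributes at most $t$. For a completed block, apply (5.2) at its right endpoint. This gives
$$Q_n\le t+C\sum_{k\ge1:\,T_k\le n}V_k\,e^{-\lambda(n-T_k)}Z_{T_k,n}.$$
The environment after $T_k$ is independent of $\mathcal F_{T_k}$, and $V_k$ is independent of $T_{k-1}$. Taking $\theta$-moments and summing over $n$ therefore gives
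$$t^\theta\sum_{n=1}^R\mathbb P(Q_n>2t)\le C\chi(\theta,\lambda)\ \mathbb EV_1^\theta\ \sum_{k\ge1}\mathbb P(T_{k-1}\le R).$$
Divide by $R$ and let $R\to\infty$. By the elementary renewal theorem and $\mathbb EV_1^\theta\le Ct^\theta$,
$$\mathbb P(\xi S(\lambda)>2t)\le C\chi(\theta,\lambda)/m.$$
Now use (6.2) and $\mathbb P(\xi\ge e^{h_c})\ge\mathbb P(\omega\ge0)>0$, and rescale $t$ by a constant. Bounded values of $t$ are covered by enlarging $C$, since $\chi\ge1$. ∎

**Proof of the lower bound in Theorem 2.** Let $h=h_c+\delta$ with $\delta$ small. For a small constant $c_0>0$, put
$$\eta=c_0\delta,\qquad\theta=\theta_c-\eta,\qquad\lambda=f(\theta,h).$$
Since $Z_n(h)\le e^{\delta n}Z_n(h_c)$, Lemma 2.1 gives $\lambda\le\delta\le\lambda_0$.

*Step 1: $\lambda$ is not too small.* Let $\nu=\delta/(h-h_a)$, so that $h_c=(1-\nu)h+\nu h_a$. Hölder's inequality over paths gives
$$Z_n(h_c)\le Z_n(h)^{1-\nu}Z_n(h_a)^\nu.$$
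Also $\mathbb EZ_n(h_a)\le1$, since it is a renewal probability. Hölder's inequality over the disorder now gives $f(p,h_c)\le\lambda$, where
$$\frac1p=\frac{1-\nu}\theta+\nu\le\frac1\theta-\nu\alpha .$$
If $c_0$ is small enough, then $p\ge\theta_c+\eta$. By Lemma 6.1,
$$\lambda\ge\exp\big(-C\eta^{-1}\log(1/\eta)\big). \tag{6.3}$$

*Step 2: the finite-volume criterion.* Suppose $\theta'\in\Theta$ and $G=\mathbb ES(\lambda)^{\theta'}<\infty$. Since $s\theta'\ge1/2$, Lemma 5.1 gives, for $k\ge1$,
$$\varrho_k(\theta',\lambda,h)\le CG^\gamma\lambda^{-1}\sum_{i\le k}(i+1)^{-1/2}e^{-\theta'\lambda(k-i)}\le CG^\gamma\lambda^{-3}k^{-1/2}.$$
Hence
$$\varrho_k(\theta',\lambda,h)\le\tfrac12\qquad\text{for }k=\lceil CG^{2\gamma}\lambda^{-6}\rceil. \tag{6.4}$$

*Step 3: a lower bound on the tail.* Suppose $\mathbb ES(\lambda)^\theta$ were finite. By (6.4) and continuity, $\varrho_k(\theta,\lambda',h)<1$ for some $0<\lambda'<\lambda$. By (6.1), this contradicts $\lambda=f(\theta,h)$. So $\mathbb ES(\lambda)^\theta=\infty$, and Lemma 6.2 gives
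$$\mathbb P(S(\lambda)>t)\ge c\,t^{-\theta_c+\eta}\qquad(t\ge1). \tag{6.5}$$

*Step 4: an upper bound on the tail.* Take $\theta'=\theta_c-2\eta$. Proposition 3.2 gives $G\le C/\eta$. By (6.1), (6.4) and Lemma 5.1,
$$\chi(\theta',\lambda)\le C\eta^{-\gamma}\sum_{n\le k}(n+1)^{-1+2s\eta}\le C\eta^{-\gamma-1}k^{2s\eta}\le\eta^{-C},$$
where the last inequality uses (6.3). Lemma 6.3 and (6.5) now yield
$$c\,t^{-\theta_c+\eta}\le\eta^{-C}\big(t^{-\theta_c}+F(h)\big)\qquad(t\ge1).$$

Choose $t=1/F(h)$. Then $t\ge1$ and $F(h)\le t^{-\theta_c}$, so $t^\eta\le\eta^{-C}$. That is,
$$\log\frac1{F(h_c+\delta)}\le C\delta^{-1}\log(1/\delta).\qquad∎$$

## References

[A] K. S. Alexander, *The effect of disorder on polymer depinning transitions*, Commun. Math. Phys. 279 (2008).

[AN] M. Aizenman, C. M. Newman, *Tree graph inequalities and critical behavior in percolation models*, J. Stat. Phys. 36 (1984).

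[AZ1] K. S. Alexander, N. Zygouras, *Quenched and annealed critical points in polymer pinning models*, Commun. Math. Phys. 291 (2009).

[AZ2] K. S. Alexander, N. Zygouras, *Path properties of the disordered pinning model in the delocalized regime*, Ann. Appl. Probab. 24 (2014).

[BG] T. Bodineau, G. Giacomin, *On the localization transition of random copolymers near selective interfaces*, J. Stat. Phys. 117 (2004).

[BGK] Q. Berger, G. Giacomin, M. Khatib, *Disorder and denaturation transition in the generalized Poland–Scheraga model*, arXiv:1807.11397.

[BGL] Q. Berger, G. Giacomin, H. Lacoin, *Disorder and critical phenomena: the α=0 copolymer model*, arXiv:1712.02261.

[BL] Q. Berger, H. Lacoin, *Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift*, arXiv:1503.07315.

[CDDHLS] X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits, Z. Shi, *The Derrida–Retaux conjecture on recursive models*, Ann. Probab. 49 (2021).

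[CdH] F. Caravenna, F. den Hollander, *A general smoothing inequality for disordered polymers*, Electron. Commun. Probab. 18 (2013).

[DGLT] B. Derrida, G. Giacomin, H. Lacoin, F. L. Toninelli, *Fractional moment bounds and disorder relevance for pinning models*, Commun. Math. Phys. 287 (2009).

[DR] B. Derrida, M. Retaux, *The depinning transition in presence of disorder: a toy model*, J. Stat. Phys. 156 (2014).

[G] G. Giacomin, *Random Polymer Models*, Imperial College Press, 2007.

[GLT] G. Giacomin, H. Lacoin, F. L. Toninelli, *Marginal relevance of disorder for pinning models*, Comm. Pure Appl. Math. 63 (2010).

[GT] G. Giacomin, F. L. Toninelli, *Smoothing effect of quenched disorder on polymer depinning transitions*, Commun. Math. Phys. 266 (2006).

[JL] S. Junk, H. Lacoin, *The tail distribution of the partition function for directed polymers in the weak disorder phase*, Commun. Math. Phys. (2025).

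[L1] H. Lacoin, *The martingale approach to disorder irrelevance for pinning models*, Electron. Commun. Probab. 15 (2010).

[L2] H. Lacoin, *The localization transition for the directed polymer in a random environment is smooth*, arXiv:2505.13382.

[L3] H. Lacoin, *Pinning and disorder relevance for the lattice Gaussian free field II: the two dimensional case*, arXiv:1512.05240.

[M] C. Monthus, *Strong disorder renewal approach to DNA denaturation and wetting: typical and large deviation properties of the free energy*, J. Stat. Mech. (2017).

[Mo] J.-C. Mourrat, *On the delocalized phase of the random pinning model*, arXiv:1010.4671.

[T1] F. L. Toninelli, *A replica-coupling approach to disordered pinning models*, Commun. Math. Phys. 280 (2008).

[T2] F. L. Toninelli, *Disordered pinning models and copolymers: beyond annealed bounds*, Ann. Appl. Probab. 18 (2008).

[TC] L.-H. Tang, H. Chaté, *Rare-event induced binding transition of heteropolymers*, Phys. Rev. Lett. 86 (2001).
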